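\documentclass[oneside]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\G}{\mathrm{G}}
\newcommand{\CP}{\mathbb{CP}^{1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\SLQ}{\mathrm{SL}(2,\overline{\mathbb{Q}})}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Furstenberg measures on $\CP$]{Dimension and absolute continuity of Furstenberg measures on $\CP$ for compactly supported random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\theta$ be a compactly supported probability measure on $\mathrm{SL}(2,\mathbb{C})$ whose support generates a semigroup that is Zariski dense over $\mathbb{R}$. Let $\mu$ be its Furstenberg measure, $h\in(0,\infty]$ its random walk entropy and $\chi$ its Lyapunov exponent. We show that $\dim\mu=\min\{2,h/(2\chi)\}$, and that $\mu$ has a density in $L^{q}$ for some $q>1$ when $h>4\chi$. No Diophantine condition is imposed, and $\theta$ need not be finitely supported or even discrete. In particular, $\mu$ is absolutely continuous whenever $\theta$ has a nonatomic part. If the support of $\theta$ is infinite, then $h>4\chi$ is also necessary for absolute continuity.
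\end{abstract}
\maketitle

\section{Introduction and the main result}

\subsection{Setup and background}

Let $\theta$ be a compactly supported Borel probability measure on $\G:=\mathrm{SL}(2,\mathbb{C})$, and let $\mathrm{S}_{\theta}$ be the semigroup generated by $\supp\theta$. Our standing assumption is that $\mathrm{S}_{\theta}$ is strongly irreducible and proximal, and preserves no generalized circle. This is the same as Zariski density in $\G$, regarded as a real algebraic group (see \cite[Section 2.9]{RR}). The Furstenberg measure $\mu$ is the unique $\theta$-stationary probability measure on $\CP$.

Let $s_{1},s_{2},\dots$ be independent with law $\theta$. We call them letters, and put $g_{n}:=s_{1}\cdots s_{n}$. The Lyapunov exponent and the random walk entropy are
\[
\chi:=\lim_{n}\tfrac{1}{n}\E\log\|g_{n}\|>0,\qquad h:=\lim_{n}\tfrac{1}{n}H(g_{n}).
\]
Here $H$ is Shannon entropy, which is infinite for a law that is not purely atomic. Thus $h=\infty$ exactly when $H(\theta)=\infty$.

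The measure $\mu$ is exact dimensional, and $\dim\mu\le\min\{2,h/(2\chi)\}$. For walks on discrete subgroups, equality goes back to Ledrappier \cite{Led}. Rapaport and Ren \cite[Theorem 1.2]{RR} proved equality when $\theta$ is finitely supported and weakly Diophantine, that is, when distinct products of length $n$ are exponentially separated for infinitely many $n$. This is the complex counterpart of a theorem of Hochman and Solomyak \cite{HS}. Rapaport and Ren expect the Diophantine hypothesis to be unnecessary.

\subsection{The main result}

We remove both the Diophantine hypothesis and the finiteness of the support. Above the critical entropy we also replace full dimension by absolute continuity. Call $\mathrm{S}_{\theta}$ \emph{uniformly discrete} if the identity is isolated in $\mathrm{S}_{\theta}^{-1}\mathrm{S}_{\theta}$.

\begin{thm}\label{thm:main}
Let $\theta$ be a compactly supported probability measure on $\G$ such that $\mathrm{S}_{\theta}$ is strongly irreducible and proximal, and preserves no generalized circle.
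\begin{enumerate}
\item We have $\dim\mu=\min\{2,h/(2\chi)\}$.
\item If $h>4\chi$, then $\mu$ is absolutely continuous, with density in $L^{q}$ for some $q>1$.
\item If $h<4\chi$, or if $h=4\chi$ and $\mathrm{S}_{\theta}$ is not uniformly discrete, then $\mu$ is singular.
\end{enumerate}
\end{thm}

By (2), any nonatomic part of $\theta$ makes $\mu$ absolutely continuous, however small its mass and however thin its support. An infinite compact set cannot generate a uniformly discrete semigroup. So when $\supp\theta$ is infinite,
\[
\mu\text{ is absolutely continuous if and only if }h>4\chi.
\]

The theorem leaves the measure class of $\mu$ undecided in one case: $\theta$ is finitely supported, $\mathrm{S}_{\theta}$ is uniformly discrete, and $h=4\chi$. This case contains the singularity problem for discrete groups, for which we refer to the recent papers \cite{Ben,Bog,KT}.

\subsection{Additional related results}

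For self-similar measures on the line, the dimension formula without separation was proved in 2026 by OpenAI \cite{OAI} and by Kittle and Kogler \cite{KK}. Both proofs rest on an inequality for the entropy of sums, and \cite{KK} points out that its use depends on commutativity. For holomorphic iterated function systems, Feng and Rapaport \cite{FR} obtain the dimension formula under exponential separation.

Absolutely continuous Furstenberg measures for finitely supported walks on $\mathrm{SL}(2,\mathbb{R})$ were constructed by Bourgain \cite{Bou}, among others. Kittle \cite{Kit} gave a sufficient condition in which $h/\chi$ must be large in terms of the rate of separation. The recent preprint \cite{AC} proves absolute continuity in the real supercritical case under exponential separation.

\subsection{About the proof}

The first step is a substitute for the Diophantine condition that holds for every $\theta$. Let $\D_{j}$ be the partition of $\mathrm{M}_{2}(\mathbb{C})$ into dyadic cubes of side $2^{-j}$. We refer to $j$ as the depth.

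\begin{thm}\label{thm:depth}
For every $h'<h$ there is an integer $A$ such that, for all large $n$, the product $g_{n}$ can be coupled with a random variable $\xi$ as follows. Given $\xi$, the law of $g_{n}$ is carried by atoms of mass at least $2^{-An}$, and
\[
H(g_{n},\D_{n^{A}}\mid\xi)\ge h'n.
\]
\end{thm}

To prove this we sample finitely many letters and replace them by algebraic matrices for which all near relations are exact. Such a passage to algebraic parameters was used for Bernoulli convolutions by Breuillard and Varj\'u \cite{BV}. We then show that the algebraic walk adds almost $h$ bits per step to the entropy of \emph{any} independent random matrix. This uses Breuillard's height gap theorem \cite{Br1} and all places of a number field at once. The argument is related to Kaimanovich's ray criterion \cite{Kai} and to the pin-down method of \cite{CFFT}. We have no control on the heights of the letters, and we handle this with record times, a device familiar from \cite{FHTV}.

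Suppose next that $h>2\chi\dim\mu$. By Theorem \ref{thm:depth}, a block of $n$ letters then carries a linear amount of entropy at depths between $cn$ and $n^{A}$. We bring the entropy of many blocks to one common scale. This idea comes from \cite{KK,OAI} and from the variance summation method of \cite{Kit}. Instead of summing variances we resample the blocks, and show that the resulting perturbation contracts high frequencies exponentially in $L^{2}$. That estimate follows the Bourgain--Gamburd method \cite{BG}, through the flattening lemma of \cite{BdS,BISG}. If $\dim\mu<2$, the contraction produces too much entropy. If $\dim\mu=2$, it can be iterated until it yields a density. The general plan of combining full dimension with a smoothing estimate is that of Shmerkin \cite{Shm}.

\subsubsection*{Structure of the paper}
Section \ref{sec:prelim} collects standard facts. Theorem \ref{thm:depth} is proved in Section \ref{sec:depth}. Section \ref{sec:conj} studies random conjugates of a matrix close to the identity. Section \ref{sec:smooth} constructs the smoothing perturbation, and Section \ref{sec:main} completes the proof of Theorem \ref{thm:main}.

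\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Logarithms are to base $2$. Implied constants, and the constants $c,C>0$, may depend on $\theta$ and may change from line to line. We put $\alpha:=\dim\mu$. We also write $\D_{j}$ for nested dyadic-like partitions of $\CP$, as in \cite[Section 2.5]{RR}. Absolutely continuous measures on $\CP$ are identified with their densities relative to normalized area. The pushforward of $\zeta$ by $g$ is $g\zeta$, and $\Theta.\zeta:=\int g\zeta\,d\Theta(g)$.

Mutual information is denoted by $I$. For independent, finitely valued elements $g,k$ of a group, $I(g;gk)=H(gk)-H(k)$. If an event has probability at least $p$ under the joint law of $(X,Y)$, and at most $\delta\le1$ under the product of the marginals, then
\begin{equation}\label{eq:fano}
I(X;Y)\ge p\log(1/\delta)-1.
\end{equation}

Points of $\CP$ are represented by unit vectors, and $d(z,z'):=|\det(z,z')|$. Let $x^{+}(g)$ be the top left singular direction of $g$, and put $x^{-}(g):=x^{+}(g^{-1})$. Then $\|gz\|\ge\|g\|\,d(z,x^{-}(g))$, and
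\begin{equation}\label{eq:geom}
d(gz,gz')=\frac{d(z,z')}{\|gz\|\|gz'\|},\qquad d(gz,x^{+}(g))\le\frac{\|g\|^{-2}}{d(z,x^{-}(g))}.
\end{equation}

\subsection{Random matrix products}

The norm cocycle is a martingale with bounded increments, up to a linear term and a bounded error \cite{BQ2}. So Azuma's inequality gives
\begin{equation}\label{eq:dev}
\PP\{|\log\|g_{n}\|-n\chi|>t\}\lesssim2^{-ct^{2}/n}.
\end{equation}
Let $\varrho$ be an irreducible proximal real representation of $\G$. By Zariski density, $\varrho(\mathrm{S}_{\theta})$ is strongly irreducible and proximal. Guivarc'h's regularity theorem and exponential contraction \cite[Chapter 14]{BQ} give $\kappa>0$ such that, for all unit vectors $v$, unit functionals $\lambda$ and $\rho>0$,
\begin{equation}\label{eq:reg}
\PP\{|\lambda(\varrho(g_{n})v)|\le\rho\|\varrho(g_{n})\|\}\lesssim\rho^{\kappa}+2^{-\kappa n}.
\end{equation}
The same holds for the inverse and the transpose of $g_{n}$. The representation on Hermitian matrices gives bounds of the same form for $\PP\{\|g_{n}z\|\le\rho\|g_{n}\|\}$ and $\PP\{d(x^{\pm}(g_{n}),z)\le\rho\}$. It also gives $\mu(B(z,\rho))\lesssim\rho^{\kappa}$.

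Call a triple $(a,b,c)$ in $\G$ \emph{degenerate} if $az=bz=cz$ for some $z\in\CP$. Equivalently,
\[
\Phi(a,b,c):=\det(a^{-1}ba^{-1}c-a^{-1}ca^{-1}b)=0.
\]
Writing inverses as adjugates, we regard $\Phi$ as an integer polynomial in the entries.

\begin{lem}\label{lem:degenerate}
Three independent copies of $g_{n}$ are degenerate with probability $O(2^{-cn})$. Two independent copies freely generate a free group with probability $1-O(2^{-cn})$.
\end{lem}

\begin{proof}
Outside an event of exponentially small probability, the three norms exceed $2^{\chi n/2}$ and the six points $x^{\pm}$ are $2^{-\chi n/10}$-separated. This follows from \eqref{eq:dev} and \eqref{eq:reg}. For the two points of a single product, use that they lie within $2^{-\chi n/2}$ of the corresponding points of its two independent halves. Any $z$ is then far from at least two of the points $x^{-}$, so by \eqref{eq:geom} it has two distinct images. The second claim follows by ping-pong.
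\end{proof}

\subsection{Dimension and entropy at unit scale}

The limit $x:=\lim x^{+}(g_{n})$ exists almost surely and has law $\mu$. The Furstenberg entropy is $h_{F}:=I(s_{1};x)$. It satisfies $I(g_{n};x)=nh_{F}$, so $h_{F}\le h$. The measure $\mu$ is exact dimensional and $\alpha=h_{F}/(2\chi)$. For finite support this is \cite[Theorem 2.14]{RR}. In general it is a case of Mukherjee's theorem \cite{Muk} on random diffeomorphisms with a single, negative Lyapunov exponent. In particular,
\begin{equation}\label{eq:upper}
\alpha\le\min\{2,h/(2\chi)\},\qquad H(\mu,\D_{n})=\alpha n+o(n).
\end{equation}

Fix a left-invariant Riemannian metric on $\G$. Let $\Q_{0}$ be the Voronoi partition of a maximal separated set, with a small fixed separation.

\begin{lem}\label{lem:coarse}
We have $H(g_{n},\Q_{0})\le2\chi\alpha n+o(n)$.
\end{lem}

\begin{proof}
With probability $1-o(1)$ we have $\log\|g_{n}\|=\chi n+O(n^{2/3})$ and $d(x,x^{+}(g_{n}))\le2^{-2\chi n+O(n^{2/3})}$. The singular value decomposition gives
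\[
\|g^{-1}g'\|\lesssim\|g\|\|g'\|\,d(x^{+}(g),x^{+}(g'))+\|g\|/\|g'\|+\|g'\|/\|g\|.
\]
So on this event the $\D_{\lfloor2\chi n\rfloor}$-cell of $x$ confines $g_{n}$ to $2^{O(n^{2/3})}$ cells of $\Q_{0}$. In any case $g_{n}$ lies in one of $2^{O(n)}$ cells. Now use \eqref{eq:upper}.
\end{proof}

\subsection{Harmonic analysis on the sphere}\label{sub:harm}

Let $K_{j}$ be the operator that averages a measure on $\CP$ over rotations, using a smooth central bump function of radius $2^{-j}$ on $\mathrm{SU}(2)$. Then $K_{j}\delta_{z}$ is supported in $B(z,O(2^{-j}))$, is bounded by $O(4^{j})$, and has Lipschitz constant $O(8^{j})$. On spherical harmonics of a given degree, $K_{j}$ is a scalar of modulus at most $1$. This scalar is at least $1/2$ if the degree is at most $c2^{j}$.

Let $\HH(a,b)$ be the span of the harmonics with degree in $[2^{a},2^{b}]$. We split a function as $F=F_{\mathrm{low}}+F_{\mathrm{mid}}+F_{\mathrm{high}}$ with $F_{\mathrm{mid}}\in\HH(a,b)$. Then
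\begin{equation}\label{eq:split}
\|F_{\mathrm{low}}\|_{C^{1}}\lesssim8^{a}\|F\|_{1},\qquad\|F_{\mathrm{high}}\|_{2}\lesssim2^{-b}\,\mathrm{Lip}(F).
\end{equation}
Finally, $\pi$ is the unitary quasi-regular representation of $\G$ on $L^{2}(\CP)$. For $g$ near the identity, $gF=(1+O(\|g-1\|))\pi(g)F$ pointwise.

\section{Entropy at polynomial depth}\label{sec:depth}

In this section we prove Theorem \ref{thm:depth}. In Sections \ref{sub:heights}--\ref{sub:decode} all matrices lie in $\SLQ$, and no constant depends on $\theta$ or on a number field.

\subsection{Heights}\label{sub:heights}

Take a number field containing the entries under discussion. Write $\int dv$ for the sum over its places, with the usual weights. Thus the product formula holds and the infinite places have total weight $1$. Let $\|g\|_{v}$ be the operator norm for the Euclidean norm if $v$ is infinite, and for the maximum norm otherwise. Put
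\[
|g|_{v}:=\log\|g\|_{v},\qquad\df_{v}(g,k):=|g|_{v}+|k|_{v}-|gk|_{v}\in[0,2|g|_{v}].
\]
The \emph{height} $\hgt(g)$ and the \emph{defect} $\df(g,k)$ are the integrals of these quantities.

We have $|g|_{v}=d_{v}(o,go)$, where $d_{v}$ is a multiple of the metric of hyperbolic $3$-space or of the Bruhat--Tits tree. These spaces are CAT(0). They satisfy Gromov's four point condition, with constant $0$ at finite places. If $pk=p'k'$, then applying that condition to $o,po,p'o,pko$ gives
\begin{equation}\label{eq:pin}
\hgt(p^{-1}p')\le\int\bigl||p|_{v}-|p'|_{v}\bigr|\,dv+\df(p,k)+\df(p',k')+O(1).
\end{equation}

\begin{lem}\label{lem:spacers}
Suppose that $a_{1},\dots,a_{N}$ have heights at most $V$, where $V\ge1$, and that no three of them are degenerate. Then for all $g,k$,
\[
\sum_{i=1}^{N}\df(g,a_{i}k)\le4\hgt(g)+C_{N}V,
\]
where $C_{N}\ge1$ depends only on $N$.
\end{lem}

\begin{proof}
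Fix $v$. The Cartan decompositions of $g$ and $k$ give unit vectors $z,z'$ with
\[
\df_{v}(g,ak)\le|a|_{v}-\log|\det(az,z')|_{v}\quad\text{for all }a.
\]
After multiplying on the left and right by matrices of norm one, $\det(az,z')$ becomes the lower left entry of $a$, up to sign. This operation preserves $\Phi$. Moreover $\Phi$ vanishes on upper triangular triples, so each of its monomials contains a lower left entry. Hence one member $a$ of each triple $(a_{i},a_{j},a_{l})$ satisfies
\[
\df_{v}(g,ak)\le C(|a_{i}|_{v}+|a_{j}|_{v}+|a_{l}|_{v}+1_{v\mid\infty})-\log|\Phi(a_{i},a_{j},a_{l})|_{v}.
\]
In particular the right side is nonnegative. By the product formula its integral is $O(V)$. Let $T_{v}$ be its sum over all triples. At most two indices $i$ have $\df_{v}(g,a_{i}k)>T_{v}$, and for these we use the bound $2|g|_{v}$. Now integrate.
\end{proof}

\begin{lem}\label{lem:commute}
There is $c_{0}>0$ such that, if $\hgt(w)\ge1/c_{0}$, then all $\gamma$ with $\hgt(\gamma),\hgt(w^{-1}\gamma w)\le c_{0}\hgt(w)$ commute with one another.
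\end{lem}

\begin{proof}
If $\gamma_{1},\gamma_{2}$ do not commute, then only scalars commute with both. So the solutions of the linear system $\gamma_{i}Z=Z(w^{-1}\gamma_{i}w)$, $i=1,2$, are the multiples of $w$. Cramer's rule and $\det w=1$ give $\hgt(w)\lesssim1+c_{0}\hgt(w)$, which is false for small $c_{0}$.
\end{proof}

The noncentral $\gamma$ in Lemma \ref{lem:commute} share one set of at most two fixed points in $\CP$. We call it $\Fix(w)$. If there is no such $\gamma$, or if $\hgt(w)<1/c_{0}$, we put $\Fix(w):=\emptyset$.

\subsection{Generic measures}

A finitely supported probability measure $\theta'$ on $\SLQ$ is \emph{$\beta$-generic} if:
\begin{itemize}
\item three independent samples are degenerate with probability at most $\beta$;
\item two independent samples generate a Zariski dense subgroup of $\SLQ$ with probability at least $0.9$.
\end{itemize}
In this subsection and the next, $s,s_{1},s_{2},\dots$ have law $\theta'$ and $g_{\ell}=s_{1}\cdots s_{\ell}$.

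For a finite set $F$, let $\widehat{h}(F)$ be the integral over $v$ of the logarithm of its joint spectral radius. We use the following result of Breuillard \cite[Proposition 1.1 and Theorem 1.2]{Br1}. If $F$ generates a Zariski dense subgroup, then after a conjugation
\begin{equation}\label{eq:gap}
1+\max_{a\in F}\hgt(a)\lesssim\widehat{h}(F).
\end{equation}

\begin{lem}\label{lem:drift}
For $0<\eta<1/100$ there are $\beta\in(0,\eta)$ and $\ell_{0}$ with the following property. Every $\beta$-generic $\theta'$ has a conjugate such that, for some $V\ge1$:
\begin{enumerate}
\item $\PP\{\hgt(s)>V\}\le\eta$, and $\E\df(g,sk)\le\eta\hgt(g)+V$ for all $g,k$;
\item $\PP\{\hgt(g_{\ell})\ge V/\eta\}\ge1/2$ for all $\ell\ge\ell_{0}$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $N:=\lceil8/\eta\rceil$ and $\beta:=\eta/(8N^{3})$. Let $V_{0}\ge1$ be minimal with $\PP\{\hgt(s)>V_{0}\}\le\beta$. Choose the conjugate so that $V_{0}$ is less than twice its infimum over all conjugates. With probability at least $1-\eta/4$, Lemma \ref{lem:spacers} applies to $N$ independent samples. Since always $\df(g,sk)\le2\hgt(g)$, this gives (1) with $V:=C_{N}V_{0}$.

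Put $T:=2V/\eta$. We claim that there is $m=m(\eta)$ such that
\begin{equation}\label{eq:escape}
\PP\{\hgt(g_{m'})\ge2T\}\ge c(\eta)>0\quad\text{for some }m'\le m.
\end{equation}
This implies (2). Indeed, for large $\ell$, with probability at least $0.9$ there is a first time $t<\ell$ with $\hgt(g_{t})\ge T$. Given $g_{t}$, part (1) and Markov's inequality show that $\df(g_{t},s_{t+1}\cdots s_{\ell})\le\hgt(g_{t})/2$ with probability at least $0.9$. In that case $\hgt(g_{\ell})\ge T/2$.

If $\PP\{\hgt(s)\ge2T\}\ge\beta/2$, then \eqref{eq:escape} holds with $m'=1$. Otherwise we condition all letters on having height less than $2T$. This changes \eqref{eq:escape} by a factor of at most $2^{m}$. By the choice of $V_{0}$, every conjugate of the conditioned law satisfies $1+\E\hgt(s)\ge\beta V_{0}/4$.

Put $e_{v}:=\inf_{p}\E d_{v}(p,sp)$ and $e:=\int e_{v}\,dv$. Then $\E\widehat{h}(\{s_{1},s_{2},s\})\le3e$. So we can fix a Zariski dense pair $a,b$ with $\E\widehat{h}(\{a,b,s\})\lesssim e$. Consider the conjugation given by \eqref{eq:gap} for $\{a,b\}$. The matrices $1,a,b,ab$ form a basis. The traces of $s,sa,sb,sab$ have Weil height $O(1+\widehat{h}(\{a,b,s\}))$. By Cramer's rule, this conjugate has $1+\E\hgt(s)\lesssim e$. Therefore $e\gtrsim\beta V_{0}$.

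Now fix $v$ and $s_{1},\dots,s_{m}$, and let $\epsilon_{i}\in\{0,1\}$ be independent fair coins. Put $p_{m}:=o$, let $p_{i-1}$ be the midpoint of $p_{i}$ and $s_{i}p_{i}$, and set $z_{i}:=s_{1}^{\epsilon_{1}}\cdots s_{i}^{\epsilon_{i}}p_{i}$. Then $z_{i-1}$ is the midpoint of the two possible values of $z_{i}$. Both lie at distance $d_{i}:=d_{v}(p_{i},s_{i}p_{i})/2$ from it. By the CAT(0) inequality, the sequences
\[
d_{v}(o,z_{i}),\qquad d_{v}(z_{0},z_{i}),\qquad d_{v}(z_{0},z_{i})^{2}-\sum_{j\le i}d_{j}^{2}
\]
are submartingales.

Let $\sigma^{2}:=\sum d_{i}^{2}$, and stop when $d_{v}(z_{0},z_{i})\ge\sigma/2$. At that time the distance is at most $3\sigma/2$. The third submartingale therefore shows that we stop with probability at least $1/4$. The second gives $\E d_{v}(z_{0},z_{m})\ge\sigma/8$, and then the first gives $\E d_{v}(o,z_{m})\ge\sigma/16$.

We have $\sigma\ge m^{-1/2}\sum d_{i}$, and $p_{i}$ is independent of $s_{i}$. Averaging over the letters and integrating over $v$, we get $\E\hgt(s_{1}^{\epsilon_{1}}\cdots s_{m}^{\epsilon_{m}})\ge\sqrt{m}\,e/32$. So for large $m=m(\eta)$, some $m'\le m$ has $\E\hgt(g_{m'})\ge4T$. Since $\hgt(g_{m'})\le2mT$, this proves \eqref{eq:escape}.
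\end{proof}

\subsection{Recovering a prefix from a product}\label{sub:decode}

Fix integers $q,q_{0}$. A \emph{configuration} consists of a tuple $w=(x_{1},\dots,x_{q_{0}q+1})$ and a matrix $k$. Its product is $\Pi:=x_{1}\cdots x_{q_{0}q+1}k$. For $i\le q_{0}$, its $i$th \emph{block} is $(x_{(i-1)q+1},\dots,x_{iq})$. Let $W_{i}$ be the product of this block and $S_{i}$ the sum of the heights of its members. Put
\[
P_{i}:=W_{1}\cdots W_{i},\qquad D_{i}:=\sum_{a\le iq}\df(x_{a},x_{a+1}\cdots x_{q_{0}q+1}k).
\]
Let $c_{1}>0$ be a small absolute constant. The configuration has \emph{type} $(i,j)$, where $i+2\le j\le q_{0}$, if
\begin{gather}
S_{t}\ge S_{1}\quad\text{and}\quad D_{t}+1\le c_{1}S_{t}\quad\text{for }t\in\{i,j\},\label{eq:T1}\\
W_{i}\cdots W_{j-1}\Fix(W_{j})\cap\Fix(W_{i})=\emptyset.\label{eq:T2}
\end{gather}

\begin{lem}\label{lem:decode}
Consider two configurations of type $(i,j)$. Suppose that corresponding blocks agree as multisets, and that $W_{t}=W_{t}'$ for $i\le t\le j$. If $\gamma\Pi=\Pi'$ and $\hgt(\gamma)\le c_{1}S_{1}$, then $\gamma P_{i-1}=\pm P_{i-1}'$.
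\end{lem}

\begin{proof}
At each place, the sum defining $D_{t}$ telescopes to
\[
\Bigl(\sum_{a\le tq}|x_{a}|_{v}-|P_{t}|_{v}\Bigr)+\df_{v}(P_{t},P_{t}^{-1}\Pi).
\]
Both terms are nonnegative, and $\sum_{a\le tq}|x_{a}|_{v}$ is the same for the two configurations. Put $\gamma_{t}:=(P_{t}')^{-1}\gamma P_{t}$. By \eqref{eq:pin}, $\hgt(\gamma_{t})\lesssim\hgt(\gamma)+D_{t}+D_{t}'+1$. The displayed expression also shows that $\hgt(W_{t})\ge S_{t}-D_{t}$.

Let $t\in\{i,j\}$. Then $\gamma_{t-1}$ and $\gamma_{t}=W_{t}^{-1}\gamma_{t-1}W_{t}$ have heights $O(c_{1}\hgt(W_{t}))$. If $\gamma_{i-1}$ were not central, its fixed point set would be $\Fix(W_{i})$. That of its conjugate $\gamma_{j-1}$ would be $\Fix(W_{j})$. This contradicts \eqref{eq:T2}.
\end{proof}

\begin{lem}\label{lem:types}
For every $\epsilon>0$ there are $q_{0},\eta,q_{1}$ as follows. Let $\theta'$ be a conjugate provided by Lemma \ref{lem:drift}, and let $\ell\ge\ell_{0}$ and $q\ge q_{1}$. Let the $x_{a}$ be independent copies of $g_{\ell}$, and let $k$ be independent of them. Then with probability at least $1-\epsilon$ the configuration has a type $(i,j)$ with $j-i+1\le\epsilon j$.
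\end{lem}

\begin{proof}
Call $t$ a record if $S_{t}$ is the largest of $S_{1},\dots,S_{t}$, with ties broken by independent uniform labels. By R\'enyi's theorem these events are independent and have probabilities $1/t$. For large $t$, the interval $[t,(1+\epsilon/2)t]$ contains two nonadjacent records with probability $\gtrsim\epsilon^{2}$. So there is $q_{0}=q_{0}(\epsilon)$ such that, with probability $1-\epsilon/2$, there are records $i,j$ with $i+2\le j\le q_{0}$ and $j-i+1\le\epsilon j$.

Condition on the $x_{a}$ with $a$ even. By Lemma \ref{lem:drift}(1), applied to the first letter of $x_{a+1}$, each term of $D_{t}$ with even index $a$ has expectation at most $\eta\hgt(x_{a})+V$. The same holds for odd indices. So, with probability at least $1-2q_{0}\sqrt{\eta}$,
\[
D_{t}\le\eta^{-1/2}\bigl(\eta(S_{1}+\dots+S_{t})+tqV\bigr)\quad\text{for all }t\le q_{0}.
\]
By Lemma \ref{lem:drift}(2), $S_{1}\ge qV/(4\eta)$ with probability $1-O(1/q)$. Then $D_{t}+1\lesssim q_{0}\sqrt{\eta}S_{t}$ at every record, which gives \eqref{eq:T1} for small $\eta$.

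A letter maps a given point to another given point with probability at most $\beta^{1/3}$. Conditioning on all letters except the first one in $W_{i+1}$, we see that \eqref{eq:T2} fails for some pair $(i,j)$ with probability at most $4q_{0}^{2}\beta^{1/3}$. Take $\eta$ small and $q_{1}$ large.
\end{proof}

\subsection{Entropy growth in algebraic models}

Let $\xi=(\xi_{1},\dots,\xi_{N})$ be an independent sample from $\theta$. For group words $u,u',u''$ in $N$ variables, of length at most $R$, consider the entries of $u-u'$ and the function $\Phi(u,u',u'')$. These are finitely many integer polynomials on $\G^{N}$. An \emph{$R$-model} of $\xi$ is a tuple $a\in\SLQ^{N}$ at which exactly the same ones vanish as at $\xi$. Put $\theta_{a}:=\frac{1}{N}\sum\delta_{a_{i}}$.

The word $[[x^{120},y^{120}],[x^{-120},y^{-120}]]$ is nontrivial, but it is a law in every proper algebraic subgroup of $\mathrm{SL}_{2}$. So for large $R$, two short words that generate a free group of rank two at $\xi$ generate a Zariski dense group at $a$.

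\begin{prop}\label{prop:growth}
Let $h'<h$. There are $m,R$ such that the following holds with probability tending to $1$ as $N\to\infty$. If $a$ is an $R$-model of $\xi$, if $g$ has law $\theta_{a}^{*m}$, and if $k\in\SLQ$ is finitely valued and independent of $g$, then
\[
H(gk)-H(k)\ge h'm.
\]
\end{prop}

\begin{proof}
We use Lemma \ref{lem:types}, with $\epsilon$ specified below. By Lemma \ref{lem:degenerate} and the law of large numbers for $U$-statistics, we may fix a large $M$ so that $\theta':=\theta_{a}^{*M}$ is $\beta$-generic. Here and below, $R$ is large in terms of all lengths involved, and assertions about $\theta'$ hold with probability tending to $1$, uniformly in $a$. We conjugate $\theta'$ as in Lemma \ref{lem:drift}, which does not affect the claim.

Put $\theta_{*}:=\theta^{*M}$. If $\theta$ is purely atomic, we identify each atom of $\theta'$ with the value of the same word at $\xi$. Then $\theta'\to\theta_{*}$ in total variation.

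\emph{Case 1: $H(\theta)<\infty$.} Take $\epsilon$ small and $\ell=\ell_{0}$. Let $g$ be the product of $n:=\lceil(q_{0}+1)/\epsilon\rceil$ blocks, so that $m=M\ell qn$. Let $\mathcal{M}=(\mathcal{M}_{i})$ be the multisets of the blocks, and let $\Lambda_{i}$ be the logarithm of the number of orderings of $\mathcal{M}_{i}$.

For letters with law $\theta_{*}$, finiteness of the entropy gives $H(\mathcal{M}_{i})=o(q)$. Also $\Lambda_{i}\le-\sum\log\theta_{*}^{*\ell}(x_{a})$, with the sum over the block. So the law of large numbers gives $\E(\Lambda_{i}-2M\ell qH(\theta))^{+}=o(q)$. Hence for a large $q\ge1/\epsilon$,
\[
H(g\mid\mathcal{M})>(h-\epsilon)m,\qquad\E(\Lambda_{i}-2M\ell qH(\theta))^{+}<\epsilon q.
\]
Both left sides are expectations of bounded functions that depend only on which products coincide. So the inequalities persist for $\theta'$.

Scan the blocks from the left. If the configuration starting at the current block has a type $(i,j)$ with $j-i+1\le\epsilon j$, mark its blocks $i,\dots,j$ and move past them. Otherwise, or if too few blocks remain, mark the current block and move on by one. By Lemma \ref{lem:types}, the expected number of marked blocks is at most $3\epsilon n$.

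Suppose we know $\mathcal{M}$, $gk$, the course of the scan, and the orderings of the marked blocks. Lemma \ref{lem:decode}, with $\gamma=1$, then determines the products of the unmarked runs one after another, each up to sign. The scan and the signs cost $O(n)$ bits. Therefore
\[
H(g\mid\mathcal{M},gk)\le O(n)+\E\sum_{i\text{ marked}}\Lambda_{i}=O(\epsilon m).
\]
It follows that $I(g;gk)\ge I(g;gk\mid\mathcal{M})\ge(h-O(\epsilon))m$.

\emph{Preparation for the other cases.} Take $\epsilon=1/100$. For $\ell\ge\ell_{0}$, let $V_{\ell}$ be minimal with $\PP\{\hgt(x_{1})\le V_{\ell}\}\ge0.99$. Then $V_{\ell}\ge V$ and $\PP\{\hgt(x_{1})\ge V_{\ell}\}\ge0.01$. Put $V^{*}:=C_{5}V_{\ell}$, with $C_{5}$ from Lemma \ref{lem:spacers}. Call a configuration \emph{typical} if it has a type, $\hgt(x_{1})\le V_{\ell}$, and $c_{1}S_{1}\ge2V^{*}$. Fix $q$, independent of $\ell$, so that this has probability at least $0.95$. Lemma \ref{lem:decode} gives:
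\begin{itemize}
\item[$(*)$] Given $X$, $w$ and $s_{0}$, at most $2q_{0}^{2}$ matrices $s$ satisfy both $\hgt(s_{0}^{-1}s)\le V^{*}$ and $X=s\Pi$ for some typical configuration $(w,k)$.
\end{itemize}
Let $s$ be a further independent letter with law $\theta'$, and put $X:=s\Pi$.

\emph{Case 2: $\theta$ is not purely atomic.} Take $\ell=\ell_{0}$, and take $M$ so large that the atoms of $\theta_{*}$ have total mass less than $0.1$. By the law of large numbers for pairs, mass at least $0.8$ of $\theta'$ lies on atoms of size $o(1)$ as $N\to\infty$. With probability at least $1/2$, the letter $s$ is such an atom, $\hgt(s)\le V$, and the configuration is typical. By $(*)$ with $s_{0}=1$ and by \eqref{eq:fano}, $I(s;(w,X))\to\infty$ uniformly in $k$. Take $g:=sx_{1}\cdots x_{q_{0}q+1}$, whose length is fixed. Then $I(g;gk)\ge I(s;X\mid w)\to\infty$.

\emph{Case 3: $\theta$ is purely atomic and $H(\theta)=\infty$.} Under $\theta_{*}$, put $b(s):=-\log\theta_{*}(s)$ and $H_{t}:=\E\min\{b,t\}$. Both $H_{t}$ and $t/H_{t}$ increase to infinity. We have $\E(b/H_{b})=\infty$. Otherwise $b/H_{b}$ would be an integrable majorant of the functions $\min\{b,t\}/H_{t}$, which have mean $1$ and tend to $0$.

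For $t$ a power of $2$, let $\mathcal{C}_{t}:=\{4t\le b<8t\}$, and put
\[
\ell_{t}:=\Bigl\lfloor\frac{t}{100(q_{0}q+1)H_{t}}\Bigr\rfloor.
\]
Then $\sum_{t}\theta_{*}(\mathcal{C}_{t})\ell_{t}=\infty$. This remains true if we keep only those $t$ with $\ell_{t}\ge\ell_{0}$ and $\theta_{*}(\mathcal{C}_{t})\ge2^{-2t}$. Fix such a $t$, take $\ell=\ell_{t}$, and condition $s$ on $\mathcal{C}_{t}$. Its atoms then have mass $O(2^{-2t})$. We claim that
\begin{equation}\label{eq:class}
I(s;X)\ge c\ell_{t}-C,
\end{equation}
with $c,C$ independent of $t$ and $k$.

Apply Markov's inequality to the sum of $\min\{b,t\}$ over the letters of $w$. It shows that $w$ lies in a fixed set $\mathcal{W}$ of at most $2^{t}$ tuples with probability at least $0.98$. Let $(s',w',k')$ be a conditionally independent copy of $(s,w,k)$ given $X$, and put $\gamma:=(s')^{-1}s$. Consider two events.
\begin{itemize}
\item $\mathcal{E}_{1}$: $s'$ is one of the matrices listed in $(*)$ for $X$, for $s_{0}=s$, and for some tuple in $\mathcal{W}$.
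\item $\mathcal{E}_{2}$: $\hgt(\gamma)>V^{*}$, $\hgt(x_{1})\le V_{\ell}$, and $\df(\gamma,\Pi)\ge\hgt(\gamma)$.
\end{itemize}
With probability at least $0.8$, both configurations are typical and $w,w'\in\mathcal{W}$. Since $\gamma\Pi=\Pi'$, we have $\df(\gamma,\Pi)+\df(\gamma^{-1},\Pi')=2\hgt(\gamma)$. By symmetry, $\PP(\mathcal{E}_{1})+2\PP(\mathcal{E}_{2})\ge0.8$.

Now let $s'$ be independent of $(s,w,k)$ instead. Then $\mathcal{E}_{1}$ has probability $O(2^{-t})$. For $\mathcal{E}_{2}$, fix everything except $x_{1}$. By Lemma \ref{lem:spacers}, any five values of $x_{1}$ in $\mathcal{E}_{2}$ include a degenerate triple. So $\mathcal{E}_{2}$ has probability $O(2^{-c\ell})$ by Lemma \ref{lem:degenerate}. As $I(s';(s,w,k))\le I(s;X)$, inequality \eqref{eq:fano} gives \eqref{eq:class}.

We may lengthen $w$ in \eqref{eq:class}, since extra letters can be absorbed into $k$. Sum over finitely many classes $\mathcal{C}_{t}$. We find $m_{0}$ such that a letter followed by at least $m_{0}$ letters has $I(s;X)\ge2Mh'$. For a product $g$ of $2m_{0}$ letters with law $\theta'$, each of the first $m_{0}$ letters therefore adds at least $2Mh'$ to $H(gk)-H(k)$. This proves the proposition with $m=2Mm_{0}$.
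\end{proof}

\subsection{Proof of Theorem \ref{thm:depth}}

Fix $h''\in(h',h)$. The conclusion of Proposition \ref{prop:growth} passes to multiples of $m$, so we may take $m$ large. Sampling the $m$ indices without replacement changes $I(g;gk)$ by $O_{m}(N^{-1}\log N)$. We can therefore fix a large $N$ such that, for $\xi$ in a set of probability close to $1$, every $R$-model satisfies
\begin{equation}\label{eq:growth}
H(\overline{g}k)\ge H(k)+h''m\quad\text{for all independent finitely valued }k.
\end{equation}
Here $g$ is the product of $m$ entries of $\xi$ sampled without replacement, and $\overline{g}$ is the corresponding product in the model. After averaging over $\xi$, the law of $g$ is exactly $\theta^{*m}$.

Fix such a $\xi$ and put $A_{0}:=8N+5$. We claim that for large $n$ there is an $R$-model $a$ such that, for all group words $u,u'$ of length at most $2mn^{2}$,
\begin{equation}\label{eq:exact}
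\|u(\xi)-u'(\xi)\|\le2^{-n^{A_{0}}/2}\quad\Longrightarrow\quad u(a)=u'(a).
\end{equation}
We use the arithmetic Nullstellensatz \cite[Theorem 1]{KPS}. Suppose that integer polynomials $f_{1},\dots,f_{r}$ in $\nu$ variables, of degree at most $D$ and logarithmic height at most $Y$, have no common zero. Then some nonzero integer equals $\sum\phi_{i}f_{i}$, where the $\phi_{i}$ are integer polynomials of degree $O_{\nu}(D^{\nu})$ and logarithmic height $O_{\nu}(D^{\nu}(Y+\log r+D))$.

Let $Q$ be the product of those polynomials in the definition of an $R$-model that do not vanish at $\xi$. As the $f_{i}$ take those that do vanish, the polynomials $\det a_{i}-1$, the entries required by \eqref{eq:exact}, and $yQ-1$ with a new variable $y$. Then $\nu=4N+1$ and $D,Y,\log r=O(n^{2})$. If there were no common zero, evaluation at $(\xi,1/Q(\xi))$ would give $1\le2^{O(n^{8N+4})-n^{A_{0}}/2}$, which is false. So there is a common zero, and hence an algebraic one. This proves the claim.

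Next let $k\in\G$ be finitely valued and independent of $g$, with $H(k)=O(n)$ and $\log\|k\|=O(n)$. Let $Z$ be the $\D_{j}$-cell of $gk$, where $j\ge n^{A_{0}}$. We show that for large $n$,
\begin{equation}\label{eq:transfer}
I(g;Z)\ge h''m-1.
\end{equation}
Define a stationary Markov chain $(k_{t})$, with $k_{0}$ distributed as $k$. Given $k_{t}$, draw a fresh copy $f_{t}$ of $g$, and let $Z_{t}$ be the cell of $f_{t}k_{t}$. Then draw $(f_{t}',k_{t+1})$ from the law of $(g,k)$ given $Z=Z_{t}$. In the model put $\gamma_{0}:=1$ and $\gamma_{t+1}:=(\overline{f_{t}'})^{-1}\overline{f_{t}}\gamma_{t}$. Since $f_{t}'$ depends on the past only through $Z_{t}$, \eqref{eq:growth} gives
\begin{align*}
H(\gamma_{t+1}\mid k_{0})&\ge H(\overline{f_{t}}\gamma_{t}\mid k_{0},f_{t}')\ge H(\overline{f_{t}}\gamma_{t}\mid k_{0})-I(g;Z)\\
&\ge H(\gamma_{t}\mid k_{0})+h''m-I(g;Z).
\end{align*}
At $\xi$, the word defining $\gamma_{n^{2}}$ takes a value within $2^{O(n^{2})-j}$ of $k_{n^{2}}k_{0}^{-1}$. By \eqref{eq:exact}, $\gamma_{n^{2}}$ is thus a function of $k_{0}$ and $k_{n^{2}}$. So $H(\gamma_{n^{2}}\mid k_{0})=O(n)$, and \eqref{eq:transfer} follows.

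For a suitable integer $C=C(m)$, the matrix $g$ and the $\D_{j+C}$-cell of $gk$ confine $k$ to $2^{8}$ cells of $\D_{j}$. Hence
\[
H(gk,\D_{j+C})\ge H(k,\D_{j})+h''m-9.
\]
For an arbitrary $\xi$ the same holds without the term $h''m$.

Now generate $g_{n}$ from $\lfloor n/m\rfloor$ independent samples of size $N$, one for each group of $m$ letters. Condition on these samples and on the leftover letters. The conditional law of $g_{n}$ has atoms of mass at least $N^{-n}$. Apply the last inequality to the groups from right to left. For large $n$, each sample satisfies \eqref{eq:transfer} with probability close to $1$. Since $m$ is large, the conditional entropy at depth $n^{A_{0}}+O(n)$ is at least $h'n$. \qed

\section{Random conjugates of a small matrix}\label{sec:conj}

In this section we show that a random conjugate of a matrix near the identity decorrelates every function of high frequency.

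\subsection{Non-concentration near hyperplanes}

\begin{lem}\label{lem:hyper}
There is $\kappa\in(0,1/4)$ such that for all nonzero $X\in\mathfrak{sl}_{2}(\mathbb{C})$, nonzero real linear functionals $\lambda$ on $\mathfrak{sl}_{2}(\mathbb{C})$, $b\in\mathbb{R}$ and $\rho>0$,
\[
\PP\bigl\{|\lambda(g_{m}^{-1}Xg_{m})-b|\le\rho\|\lambda\|\|X\|\|g_{m}\|^{2}\bigr\}\lesssim\rho^{\kappa}+2^{-\kappa m}.
\]
\end{lem}

\begin{proof}
Write $\lambda(Z)=\mathrm{Re}\tr(ZY)$ with $Y$ traceless, and normalize $\|X\|=\|Y\|=1$. Split $g_{m}=ww'$ into two halves. Put $\widehat{X}:=w^{-1}Xw/\|w\|^{2}$ and $\widehat{Y}:=w'Y(w')^{-1}/\|w'\|^{2}$. We first show that every real subspace $E$ of dimension at most $3$ satisfies
\begin{equation}\label{eq:subspace}
\PP\{d(\widehat{X},E)\le\tau\},\ \PP\{d(\widehat{Y},E)\le\tau\}\lesssim\tau^{c}+2^{-cm}.
\end{equation}
Choose complex linear functionals $l_{1},l_{2},l_{3}$ whose real parts are orthonormal and vanish on $E$. For $i=2$ or $i=3$ we have $|\langle l_{1},l_{i}\rangle|^{2}\le1/2$. The Hermitian form $\mathrm{Im}(l_{1}\overline{l_{i}})$ then has norm $\gtrsim1$, and it is $O(\tau)$ at bounded points within $\tau$ of $E$. The representation of $\G$ on Hermitian tensors over $\mathfrak{sl}_{2}(\mathbb{C})$ is irreducible and proximal, with norm $\|g\|^{4}$. So \eqref{eq:reg} gives \eqref{eq:subspace}.

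Let $p$ be the probability in the lemma. Take four independent copies $w_{i}$ of $w$ and four independent copies $w_{j}'$ of $w'$. By two applications of Jensen's inequality, all sixteen products $w_{i}w_{j}'$ lie in the event with probability at least $p^{16}$. In that case the matrix $(\mathrm{Re}\tr\widehat{X}_{i}\widehat{Y}_{j})$ is within $O(\rho)$ of $(b\|w_{i}\|^{-2}\|w_{j}'\|^{-2})$, which has rank at most one.

By \eqref{eq:subspace}, outside an event of probability $O(\tau^{c}+2^{-cm})$, both families $(\widehat{X}_{i})$ and $(\widehat{Y}_{j})$ have least singular value $\gtrsim\tau^{4}$. The form $\mathrm{Re}\tr$ is the Euclidean inner product composed with an isometry. Two $4$-dimensional subspaces of $\mathbb{R}^{6}$ share a plane. So the second singular value of $(\mathrm{Re}\tr\widehat{X}_{i}\widehat{Y}_{j})$ is $\gtrsim\tau^{8}$. Taking $\tau=C\rho^{1/8}$ gives $p^{16}\lesssim\tau^{c}+2^{-cm}$.
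\end{proof}

\subsection{Decay of correlations}

Fix a small neighborhood $U$ of the identity, and identify it with its image in $\mathrm{PSL}(2,\mathbb{C})$. Let $P_{\delta}$ be the normalized indicator of the $\delta$-ball at the identity, and write $E^{(\rho)}$ for the $\rho$-neighborhood of $E$. We use the flattening lemma \cite[Lemma 4.1]{BISG}, which originates in \cite{BdS}, in the following form.

\begin{lem}\label{lem:flat}
For $a,\kappa'>0$ there is $\tau>0$ such that the following holds for small $\delta$. Let $\nu$ be a symmetric probability measure on $U$ with $\|\nu*P_{\delta}\|_{2}\ge\delta^{-a}$. Suppose that $\nu*\nu(\mathrm{H}^{(\rho)})\le\delta^{-\tau}\rho^{\kappa'}$ for all $\rho\ge\delta$ and all proper closed connected subgroups $\mathrm{H}$. Then $\|\nu*\nu*P_{\delta}\|_{2}\le\delta^{\tau}\|\nu*P_{\delta}\|_{2}$.
\end{lem}

It will be important that the exponent in the next statement depends polynomially on $p/J$.

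\begin{prop}\label{prop:decay}
There are $c_{2},C>0$ such that the following holds for large $p$ and $\sqrt{p}\le r\le c_{2}p$. Let $w$ be a product of a fixed number, at least $p$, of letters, and let $\gamma\in\G$. Let $E$ be an event of probability at least $1/2$ on which
\[
2^{-7r}\le\|\gamma-1\|\|w\|^{2}\le2^{-r/2}.
\]
Then for $p/10\le J\le p^{2}$ and every unit vector $f\in\HH(J,2J)$,
\[
\E\bigl(1_{E}|\langle\pi(w^{-1}\gamma w)f,f\rangle|\bigr)\le2^{-p(p/(20J))^{C}}.
\]
\end{prop}

\begin{proof}
A proper closed connected subgroup $\mathrm{H}$ is conjugate into the upper triangular group, $\mathrm{SL}(2,\mathbb{R})$ or $\mathrm{SU}(2)$. So each coset $g\mathrm{H}$ lies in a real linear subspace of $\mathrm{M}_{2}(\mathbb{C})$ of codimension at least $2$. Choose a real functional of norm one that vanishes on this subspace and on the scalar matrix $i$. If $g\mathrm{H}$ passes near the identity, this functional is small at the identity. Its restriction to $\mathfrak{sl}_{2}(\mathbb{C})$ then has norm at least $1/2$. In particular, $U\cap(g\mathrm{H})^{(\rho)}$ has Haar measure $O(\rho)$.

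Let $\nu$ be the law of $w^{-1}\gamma w$ given $E$. The trace is constant on its support, and the traceless part of $\gamma$ has norm comparable to $\|\gamma-1\|$. So Lemma \ref{lem:hyper} gives $\nu((g\mathrm{H})^{(\rho)})\lesssim(2^{7r}\rho)^{\kappa}+2^{-\kappa p}$.

Take $\tau$ from Lemma \ref{lem:flat} with $a=1/100$ and $\kappa'=\kappa/2$. Put $c_{2}:=\tau/10$ and $\delta_{j}:=2^{-2^{j}p}$. Say that a measure satisfies $(N_{j})$ if it gives mass at most $\delta_{0}^{-\tau/2}\rho^{\kappa}$ to every $(g\mathrm{H})^{(\rho)}$ with $\rho\ge\delta_{j}$. This property survives convolution on the left by a probability measure, and $\nu$ satisfies $(N_{0})$.

Put $s:=2^{\lceil4/\tau\rceil}$ and $\nu_{j}:=(\check{\nu}*\nu)^{*s^{j+1}}$, where $\check{\nu}$ is the image of $\nu$ under inversion. We only use $j$ with $2^{j}\le20J/p$. Then the number of factors is polynomial in $p$, so all supports stay well inside $U$. We claim that $\nu_{j}$ satisfies $(N_{j})$ and
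\begin{equation}\label{eq:flat}
\|\nu_{j}*P_{\delta_{j}}\|_{2}\le\delta_{j}^{-1/100}.
\end{equation}
Since $\|P_{\delta}\|_{2}\lesssim\delta^{-3}$, the case $j=0$ follows from at most $\lceil4/\tau\rceil$ applications of Lemma \ref{lem:flat}. For $j\ge1$ we have $\delta_{j}=\delta_{j-1}^{2}$. So $(N_{j-1})$ implies the non-concentration hypothesis of that lemma at scale $\delta_{j}$, and \eqref{eq:flat} follows in the same way. For $\delta_{j}\le\rho\le\delta_{j-1}$, Cauchy--Schwarz then gives $\nu_{j}((g\mathrm{H})^{(\rho)})\lesssim\rho^{1/2-1/50}$. This proves $(N_{j})$.

The function $\varphi(g):=|\langle\pi(g)f,f\rangle|^{2}$ is positive definite, with $\varphi(1)=1$. It is $O(4^{J})$-Lipschitz on $U$. Schur orthogonality gives $\int_{\mathrm{SU}(2)}\varphi(ug)\,du\le2^{-J}$ for every $g$, so $\int_{U}\varphi\lesssim2^{-J}$. Choose $j$ with $2^{-20J}\le\delta_{j}\le2^{-10J}$. By \eqref{eq:flat},
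\[
\int\varphi\,d\nu_{j}\le O\bigl(\delta_{j}^{-1/100}2^{-J/2}+4^{J}\delta_{j}\bigr)\le2^{-J/4}.
\]
By positive definiteness and the spectral theorem, $(\int\varphi\,d\nu)^{2s^{j+1}}\le\int\varphi\,d\nu_{j}$. Since $s^{j+1}\le(20J/p)^{O(1)}$, Cauchy--Schwarz completes the proof.
\end{proof}

\section{Smoothing by resampling}\label{sec:smooth}

The following proposition is the common source of parts (1) and (2) of Theorem \ref{thm:main}.

\begin{prop}\label{prop:smooth}
Suppose that $h>2\chi\alpha$. There are $c,C>0$ and an integer $A$ such that the following holds for all large $n$ and all integers $2\le L\le n^{c}$ and $n^{A}\le k\le2n^{A}$. There is a set $\T$ of $O(L)$ integers in $[k-Ln,k-n]$. For each $t\in\T$ there are a bounded stopping time $\tau_{t}$, an event $E_{t}$ determined at time $\tau_{t}$ (with auxiliary randomness), and a random measure $\Theta_{t}$ on $\G$ of mass at most $1$, such that:
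\begin{enumerate}
\item The $E_{t}$ are disjoint and $\PP(\bigcup E_{t})\ge1-C2^{-cL}$. The measure $\E\Theta_{t}$ is the law of $g_{\tau_{t}}$ restricted to $E_{t}$.
\item The bound $|2\log\|g_{\tau_{t}}\|-t|\le n^{0.9}$ holds on $E_{t}$, and it holds with probability $1-o(1)$. Any $g,g'\in\supp\Theta_{t}$ satisfy $\|g^{-1}g'-1\|\le2^{-cn}$.
\item For all $f\in\HH(n/10,8Ln)$ we have $\E\|\pi(\Theta_{t})f\|_{2}^{2}\le2^{-nL^{-C}}\|f\|_{2}^{2}$.
\end{enumerate}
\end{prop}

We may assume that $L$ exceeds a large constant. Fix $h'\in(2\chi\alpha,h)$, and let $A$ be two more than the integer in Theorem \ref{thm:depth}. Put
\[
j_{*}:=\lfloor n\min\{\chi,(h'-2\chi\alpha)/100\}\rfloor,\quad p:=\lfloor j_{*}/(5\chi)\rfloor,\quad r:=\lfloor\min\{c_{2}p,j_{*}/2\}\rfloor.
\]
All three numbers are comparable to $n$. An event is \emph{negligible} if it has probability $O(2^{-n^{1/3}})$.

\subsection{Partitions}

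In each cell of $\Q_{0}$, with center $g_{*}$, use the coordinate $g_{*}^{-1}u\in\mathrm{M}_{2}(\mathbb{C})$. Let $\Q_{j}$ be the refinement of $\Q_{0}$ by a translate of $\D_{j}$ in this coordinate, with the same translation for all $j$. Call $u$ \emph{isolated} if
\[
\|u^{-1}u'-1\|\ge2^{-j-r}\quad\text{for all }j\le3n^{A}\text{ and }u'\in\Q_{0}(u)\setminus\Q_{j}(u).
\]
By averaging over the translation, we can arrange that $g_{n}$ is isolated outside a negligible event.

Let $(u,\xi)$ be the coupling from Theorem \ref{thm:depth}, with $u$ distributed as $g_{n}$. Let $\iota_{j}\in[0,An]$ be minus the logarithm of the conditional mass of $\Q_{j}(u)$ given $\xi$. It is nondecreasing in $j$. Lemma \ref{lem:coarse} gives $\E\iota_{4j_{*}}\le2\chi\alpha n+32j_{*}+o(n)$. Theorem \ref{thm:depth} gives $\E\iota_{n^{A-1}}\ge h'n-O(1)$. So
\begin{equation}\label{eq:hidden}
\E(\iota_{n^{A-1}}-\iota_{4j_{*}})\ge cn.
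\end{equation}

\subsection{A local estimate for the norm}

Group the letters into successive products $v_{1},u_{1},v_{2},u_{2},\dots$ of length $n$, and put $G_{b}:=v_{b}u_{b}$. Attach a copy $\xi_{b}$ of $\xi$ to each $u_{b}$, independently, and let $\iota_{j}(b)$ be the corresponding variables. We need an estimate of $2\log\|G_{1}\cdots G_{b}\|$ that depends only weakly on each single factor.

Let $\widehat{u}_{b}$ be a fixed representative of the cell $\Q_{j_{*}}(u_{b})$, and put $\widehat{G}_{b}:=v_{b}\widehat{u}_{b}$. Fix a unit row vector $y_{0}$, and let $y_{b}$ be $y_{0}\widehat{G}_{b}$ normalized. Round $2\log\|y_{b-1}\widehat{G}_{b}\|$ to a multiple of $n^{-A}$. If the result differs from $4\chi n$ by more than $n^{3/4}$, replace it by $4\chi n$. Let $\sigma_{b}$ be the sum of the first $b$ of these increments. Outside a negligible event,
\begin{equation}\label{eq:clock}
\bigl|2\log\|G_{a+1}\cdots G_{b}\|-(\sigma_{b}-\sigma_{a})\bigr|\le n^{3/4}\quad\text{for }0\le a<b\le n^{A}.
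\end{equation}

To see this, let $y_{b}^{*}$ be $y_{0}G_{1}\cdots G_{b}$ normalized. By \eqref{eq:dev} and \eqref{eq:reg}, we may assume that $|\log\|G_{b}\|-2\chi n|\le n^{0.7}$ and
\[
\|y_{0}G_{b}\|\ge2^{-n^{2/3}}\|G_{b}\|,\qquad\|y_{a}^{*}G_{a+1}\cdots G_{b}\|\ge2^{-n^{2/3}}\|G_{a+1}\cdots G_{b}\|.
\]
Then $d(y_{b},y_{b}^{*})\le2^{-cn}$ by \eqref{eq:geom}. So the $b$th increment is $2\log\|y_{b-1}^{*}G_{b}\|+O(n^{-A})$. These terms telescope, which gives \eqref{eq:clock}.

\subsection{Choice of a scale}

Let $\T:=\{k-Ln+ir:0\le i<\lfloor(L-1)n/r\rfloor\}$. For $t\in\T$ put $j_{b}:=t+r-\lfloor\sigma_{b}\rfloor$, and let $B=B(t)$ be the first $b$ with $j_{b}\le4\chi n+2j_{*}$. Then $B\le n^{A}$. We have $j_{b}\ge j_{*}$ for $b\le B$, and $j_{b}+r\le4j_{*}$ for $b>B$. Define
\[
\mathcal{I}(t):=\sum_{b\le B}\bigl(\iota_{j_{b}+r}(b)-\iota_{j_{b}}(b)\bigr).
\]

\begin{lem}\label{lem:success}
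There is $c_{3}>0$ such that $\max_{t\in\T}\mathcal{I}(t)\ge c_{3}n$ with probability at least $1-2^{-cL}$.
\end{lem}

\begin{proof}
Put $\bar{\iota}_{j}:=\iota_{\max\{j,4j_{*}\}}$, $t_{0}:=\min\T+r$ and $t_{1}:=\max\T+2r-\lceil5\chi n\rceil$. Summing over $t$ telescopes, and gives
\[
\sum_{t\in\T}\mathcal{I}(t)\ge\sum_{b\ge1}Y_{b},\qquad Y_{b}:=\bar{\iota}_{t_{1}-\lfloor\sigma_{b-1}\rfloor}(b)-\bar{\iota}_{t_{0}-\lfloor\sigma_{b-1}\rfloor}(b)\in[0,An].
\]
We have $t_{0}\ge n^{A-1}$, and $\sigma_{b}$ increases from $0$ in steps of at most $5\chi n$. So every $j\in[4j_{*},n^{A-1})$ lies in at least $cL$ of the intervals $[t_{0},t_{1})-\lfloor\sigma_{b-1}\rfloor$. By \eqref{eq:hidden}, the conditional expectations $\overline{Y}_{b}$ of $Y_{b}$ given the earlier factors satisfy $\sum\overline{Y}_{b}\ge c'Ln$ almost surely.

The sequence $\exp\sum_{a\le b}(\overline{Y}_{a}/2-Y_{a})/(An)$ is a supermartingale. Hence $\sum Y_{b}\ge c'Ln/4$ with probability at least $1-e^{-c'L/(4A)}$. Since $|\T|=O(L)$, the lemma follows.
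\end{proof}

Let $w$ be the product of the $m:=\lfloor(j_{B}-r)/(2\chi)\rfloor$ letters that follow $G_{B}$. Note that $p\le m=O(n)$. Put $\tau_{t}:=2nB+m$, so that $g_{\tau_{t}}=G_{1}\cdots G_{B}w$. Let $E_{t}$ be the event that:
\begin{itemize}
\item $t$ is the least element of $\T$ with $\mathcal{I}(t)\ge c_{3}n$;
\item $u_{1},\dots,u_{B}$ are isolated, and \eqref{eq:clock} holds for $b\le B$;
\item $|2\log\|w\|-(j_{B}-r)|\le n^{3/4}$ and $|2\log\|g_{\tau_{t}}\|-t|\le n^{0.9}$.
\end{itemize}
Since $B(t)$ is nondecreasing in $t$, this event is determined at time $\tau_{t}$. By \eqref{eq:dev} and \eqref{eq:reg}, the last two conditions fail only on a negligible event.

Let $\Theta_{t}$ be the conditional law of $g_{\tau_{t}}$, restricted to $E_{t}$, given
\[
B,\qquad w,\qquad\bigl(v_{b},\xi_{b},\Q_{j_{b}}(u_{b})\bigr)_{b\le B}.
\]
Part (1) of Proposition \ref{prop:smooth} and the first sentence of part (2) now hold.

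\subsection{Completion of the proof of Proposition \ref{prop:smooth}}

The numbers $B,m,j_{b}$ depend on the $u_{a}$ only through their $\Q_{j_{*}}$-cells. So, given the data above, $u_{1},\dots,u_{B}$ are independent. Each $u_{b}$ has its law given $\xi_{b}$, conditioned on its $\Q_{j_{b}}$-cell.

For all $b$ and $j$, draw in advance an element $u_{b,j}'$ from the law given $\xi_{b}$ conditioned on $\Q_{j}(u_{b})$. Put $u_{b}':=u_{b,j_{b}}'$ and $G_{b}':=v_{b}u_{b}'$. This produces a conditionally independent copy of the word. Let $E_{t}'$ be the event $E_{t}$ for this copy, and put
\[
\gamma_{b}:=(G_{1}\cdots G_{b})^{-1}G_{1}'\cdots G_{b}'=(G_{b}^{-1}\gamma_{b-1}G_{b})(u_{b}^{-1}u_{b}').
\]
Then
\begin{equation}\label{eq:pairs}
\E\|\pi(\Theta_{t})f\|_{2}^{2}\le\E\bigl(1_{E_{t}\cap E_{t}'}|\langle\pi(w^{-1}\gamma_{B}w)f,f\rangle|\bigr).
\end{equation}

The matrix $\gamma_{b}$ is the product, over $a\le b$, of the conjugates of $u_{a}^{-1}u_{a}'$ by $G_{a+1}\cdots G_{b}$. We have $\|u_{a}^{-1}u_{a}'-1\|\lesssim2^{-j_{a}}$. So on $E_{t}$, \eqref{eq:clock} gives
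\begin{equation}\label{eq:above}
\|\gamma_{b}-1\|\le2^{-j_{b}+2n^{3/4}}\quad\text{for }b\le B.
\end{equation}
Hence $\|w^{-1}\gamma_{B}w-1\|\le2^{-r/2}$, which completes part (2).

Next we rule out cancellation between the blocks. We claim that on $E_{t}\cap E_{t}'$, outside an event of probability $2^{-cn}$,
\begin{equation}\label{eq:below}
\|\gamma_{B}-1\|\ge2^{-j_{B}-5r}.
\end{equation}
Given the original word and the $\xi_{b}$, the probability that $u_{b}'\in\Q_{j_{b}+r}(u_{b})$ for all $b\le B$ is $2^{-\mathcal{I}(t)}\le2^{-c_{3}n}$. Otherwise isolation gives $\|u_{b}^{-1}u_{b}'-1\|\ge2^{-j_{b}-2r}$ for some $b\le B$. By the recursion for $\gamma_{b}$ and by \eqref{eq:clock}, one of $a=b-1$ and $a=b$ then satisfies
\begin{equation}\label{eq:partial}
\|\gamma_{a}-1\|\ge2^{-j_{a}-3r}.
\end{equation}
If $a=B$ we are done. If $a<B$, write
\[
\gamma_{B}=W^{-1}(v_{a+1}^{-1}\gamma_{a}v_{a+1})W',\qquad W:=u_{a+1}G_{a+2}\cdots G_{B},
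\]
with $W'$ defined in the same way from the copy.

Fix $a$, and fix all random variables except $v_{a+1}$, including all the $u_{b,j}'$. This determines $\gamma_{a}$. The factor $v_{a+1}$ affects only two increments of $(\sigma_{b})$, and each increment has at most $n^{A+1}$ possible values. So $(B,W,W')$ takes at most $n^{2A+2}$ values.

For each such value, some matrix coefficient $Z\mapsto\langle W^{-1}ZW'z,z'\rangle$, with $z,z'$ unit vectors, has norm $\gtrsim\|W\|\|W'\|$ on $\mathfrak{sl}_{2}(\mathbb{C})$. Apply Lemma \ref{lem:hyper} to its real part and to the traceless part of $\gamma_{a}$. Take a union bound over these values and over $a$. Outside an event of probability $2^{-cn}$, we get
\[
\|\gamma_{B}-1\|\ge2^{-r}\|\gamma_{a}-1\|\|v_{a+1}\|^{2}\|W\|\|W'\|.
\]
By \eqref{eq:clock} for both copies, $\|v_{a+1}\|^{2}\|W\|\|W'\|\ge2^{\sigma_{B}-\sigma_{a}-n^{3/4}}$. With \eqref{eq:partial}, this proves \eqref{eq:below}.

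Given $\gamma_{B}$ and $j_{B}$, the matrix $w$ is a fresh product of $m$ letters. When \eqref{eq:above} and \eqref{eq:below} hold, Proposition \ref{prop:decay} applies, with $E$ the event $|2\log\|w\|-(j_{B}-r)|\le n^{3/4}$. So for a unit vector $f\in\HH(J,2J)$ with $n/10\le J\le8Ln$, the right side of \eqref{eq:pairs} is at most $2^{-cn}+2^{-nL^{-C}}$. A general $f\in\HH(n/10,8Ln)$ is an orthogonal sum of $O(\log L)$ such pieces. Increasing $C$, and using $L\le n^{c}$ with $c$ small, we obtain part (3). \qed

\section{Proof of the main result}\label{sec:main}

For every bounded stopping time $\tau$ we have $\mu=\E(g_{\tau}\mu)$. Proposition \ref{prop:smooth}(1) therefore gives
\begin{equation}\label{eq:decomp}
\mu=\E(\Theta_{t}.\mu)+\E(1_{E_{t}^{c}}\,g_{\tau_{t}}\mu),\qquad\Bigl\|\mu-\sum_{t\in\T}\E(\Theta_{t}.\mu)\Bigr\|_{1}\lesssim2^{-cL},
\end{equation}
where $\|\cdot\|_{1}$ is total variation.

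\subsection{Proof of Theorem \ref{thm:main}(1)}

In view of \eqref{eq:upper}, suppose that $\alpha<\min\{2,h/(2\chi)\}$. Fix a large $L$, let $n\to\infty$, and put $e_{t}:=H(\mu,\D_{t+n}\mid\D_{t})$.

Let $|2\log\|g\|-t|\le n^{0.9}$, and let $\Theta$ be a probability measure on $U$. The ball $B(x^{-}(g),2^{-n^{0.9}})$ has $\Theta.\mu$-mass $o(1)$. Outside it, $g$ multiplies distances by $2^{-t+O(n^{0.9})}$. As in \cite[Lemma 6.5]{RR}, it follows that
\begin{equation}\label{eq:scale}
H(g(\Theta.\mu),\D_{t+n}\mid\D_{t})\ge H(\Theta.\mu,\D_{n})-o(n).
\end{equation}
Stop the walk when $2\log\|g_{i}\|$ first exceeds $t$. By concavity of conditional entropy, $e_{t}\ge\alpha n-o(n)$ for every $t$.

Let $k\in[n^{A},2n^{A}]$, and choose $t\in\T$ with $\PP(E_{t})\ge p_{0}$, where $p_{0}=p_{0}(L)>0$. By exact dimensionality, $\mu$ has a restriction $\zeta$ of mass $1-o(1)$ with $\|K_{j}\zeta\|_{2}^{2}\le2^{(2-\alpha)j+o(n)}$ for $j=n/2$ and $j=n$. Split $F:=K_{n}\zeta$ with $F_{\mathrm{mid}}\in\HH(n/10,8Ln)$. By Section \ref{sub:harm}, $\|F_{\mathrm{low}}\|_{2}\le2\|K_{n/2}\zeta\|_{2}$ and $\|F_{\mathrm{high}}\|_{2}\lesssim1$. Since $\alpha<2$, Proposition \ref{prop:smooth}(3) gives $\epsilon>0$, independent of $n$, with
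\[
\E\|\pi(\Theta_{t})F\|_{2}^{2}\le2^{(2-\alpha-3\epsilon)n}.
\]
Consider the outcomes for which $\Theta_{t}$ has mass at least $p_{0}/4$ and $\|\pi(\Theta_{t})F\|_{2}^{2}\le2^{(2-\alpha-2\epsilon)n}$. They carry mass at least $p_{0}/2$ of $\E\Theta_{t}$. For such an outcome pick $g\in\supp\Theta_{t}$, and let $\Theta$ be $g^{-1}\Theta_{t}$ normalized. Then $\|\Theta.F\|_{2}^{2}\lesssim2^{(2-\alpha-2\epsilon)n}$, and Jensen's inequality gives $H(\Theta.\mu,\D_{n})\ge(\alpha+\epsilon)n$. By \eqref{eq:decomp}, \eqref{eq:scale} and concavity,
\[
e_{t}\ge(\alpha+p_{0}\epsilon/3)n.
\]

Thus every interval of length $Ln$ in $[n^{A},2n^{A}]$ contains such a $t$. Since $|e_{t+1}-e_{t}|=O(1)$, the average of $e_{t}$ over $[n^{A},2n^{A}]$ is at least $(\alpha+c)n$. But this average telescopes, and by \eqref{eq:upper} it equals $(\alpha+o(1))n$. This contradiction proves (1). \qed

\subsection{Proof of Theorem \ref{thm:main}(2)}

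Let $h>4\chi$. Then $\alpha=2$ by part (1), and Proposition \ref{prop:smooth} applies. Put
\[
\epsilon(k):=\max\bigl\{2-H(\mu,\D_{k})/k,\ k^{-1/(10A)}\bigr\},
\]
so that $\epsilon(k)\to0$. The first lemma turns this information at one scale into a bound on the density at all much finer scales.

\begin{lem}\label{lem:sparse}
Let $k$ be large, $\epsilon:=\epsilon(k)$ and $J\ge k^{2}$. Then
\[
\|(K_{J}\mu-2^{C\sqrt{\epsilon}J})^{+}\|_{1}\le2^{-J^{1/3}}.
\]
\end{lem}

\begin{proof}
Let $Z$ be the union of the cells $D\in\D_{k}$ with $\mu(D)\le2^{(\sqrt{\epsilon}-2)k}$. Markov's inequality gives $\mu(Z^{c})\lesssim\sqrt{\epsilon}$. Put $m:=\lfloor k/(2\chi)\rfloor$ and $B_{g}:=B(x^{+}(g),2^{-k+2k^{0.9}})$. Call a pair $(g,z)$ good if
\[
|2\log\|g\|-k|\le k^{0.9},\qquad g\mu(Z\cap B_{g})\ge1/2,\qquad gz\in B_{g}.
\]
By \eqref{eq:geom}--\eqref{eq:reg} and stationarity, $(g_{m},z)$ is good with probability $1-O(\sqrt{\epsilon})$, uniformly in $z$.

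Split the operator $F\mapsto\theta^{*m}.F$ into the contributions of good and bad pairs. The bad part has $L^{\infty}$ norm $2^{O(k)}$. For the good part, fix a point $y$. Consider the $g$ that satisfy the first two conditions and have $y\in B_{g}$. Their Jacobians are at most $2^{2k+2k^{0.9}}$. Their total $\theta^{*m}$-mass is at most $2\mu(Z\cap B(y,2^{1-k+2k^{0.9}}))$. So the good part has $L^{\infty}$ norm $2^{O(\sqrt{\epsilon}k)}$.

Start from normalized area, and apply $N:=\lceil C'J/k\rceil$ independent copies of $g_{m}$. There are $O(\sqrt{\epsilon}N)$ bad steps, outside an event of probability $2^{-c\sqrt{\epsilon}N}$. Summing over the patterns of bad steps, the remaining measure has density at most $2^{N+O(\sqrt{\epsilon}kN)}=2^{O(\sqrt{\epsilon}J)}$. For large $C'$, \eqref{eq:geom}--\eqref{eq:reg} show that the final point is within $2^{-2J}$ of a point with law $\mu$, outside an event of probability $2^{-cJ}$. Applying $K_{J}$ proves the lemma.
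\end{proof}

\begin{lem}\label{lem:step}
There is $b>0$ such that the following holds for large $k_{0}$. Put $L:=\lfloor\epsilon(k_{0})^{-b}\rfloor$. Let $k\ge k_{0}^{3A}$, $n:=\lfloor k^{1/A}\rfloor$ and $0\le i\le n$. Then
\[
\|K_{k+i}\mu-K_{k}\mu\|_{1}\lesssim2^{-cL}.
\]
\end{lem}

\begin{proof}
For small $b$, the triple $n,L,k$ is allowed in Proposition \ref{prop:smooth}, and $L\le n^{1/4}$. Put $\Delta:=K_{k+i}-K_{k}$. By \eqref{eq:decomp}, it suffices to show that $\E\|\Delta(\Theta_{t}.\mu)\|_{1}\lesssim2^{-n^{1/3}}$ for each $t\in\T$.

Put $J:=2Ln$ and $F:=\min\{K_{J}\mu,2^{C\sqrt{\epsilon(k_{0})}J}\}$, and write
\[
\mu=(\mu-K_{J}\mu)+(K_{J}\mu-F)+F_{\mathrm{high}}+F_{\mathrm{low}}+F_{\mathrm{mid}},
\]
with $F_{\mathrm{mid}}\in\HH(n/10,8Ln)$. The second and third terms have norm $O(2^{-n^{1/3}})$, by Lemma \ref{lem:sparse} and \eqref{eq:split}.

Let $g\in\supp\Theta_{t}$. The operator $K_{J}$ moves points by $O(2^{-J})$. Applying \eqref{eq:geom} outside $B(x^{-}(g),2^{-n})$, we get
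\[
\|\Delta g(\mu-K_{J}\mu)\|_{1}\lesssim2^{k+n}\,2^{2n}\|g\|^{-2}\,2^{-J}+2^{-cn}\lesssim2^{-cn}.
\]
If $u$ is a rotation within $O(2^{-k})$ of the identity, then $g^{-1}ug$ is within $O(2^{-k}\|g\|^{2})$ of the identity. Since $t\le k-n$, \eqref{eq:split} gives
\[
\|\Delta(gF_{\mathrm{low}})\|_{1}\lesssim2^{-k}\|g\|^{2}\,2^{3n/10}\le2^{-n/2}.
\]
Finally, parts (2) and (3) of Proposition \ref{prop:smooth} give
\[
\E\|\Theta_{t}.F_{\mathrm{mid}}\|_{1}=\E\|(g^{-1}\Theta_{t}).F_{\mathrm{mid}}\|_{1}\lesssim\bigl(2^{-nL^{-C}/2}+2^{-cn}\bigr)\|F\|_{2}.
\]
Here $\log\|F\|_{2}\lesssim L^{1-1/(2b)}n$. For small $b$, the right side is therefore $O(2^{-\sqrt{n}})$.
\end{proof}

Keep the notation of Lemma \ref{lem:step}. By concavity, $H(K_{k}\mu,\D_{k+n}\mid\D_{k})\ge2n-O(1)$. The corresponding entropies of $K_{k+n}\mu$ and $\mu$ differ by $O(1)$. So the lemma gives
\[
H(\mu,\D_{k+n}\mid\D_{k})\ge2n-O(2^{-cL}n+1).
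\]
Sum this over consecutive intervals from $k_{0}^{3A}$ to $k_{1}:=k_{0}^{6A}$. We get $2-H(\mu,\D_{k_{1}})/k_{1}\lesssim2^{-cL}+k_{0}^{-3}$. For large $k_{0}$ it follows that
\[
\epsilon(k_{1})\le\max\bigl\{\epsilon(k_{0})^{12A},\ k_{1}^{-1/(10A)}\bigr\}.
\]
Iterate, with $k_{j+1}:=k_{j}^{6A}$. The ratio $\log(1/\epsilon(k_{j}))/\log k_{j}$ at least doubles at each step until it equals $1/(10A)$, and then it keeps that value. Now apply Lemma \ref{lem:step} with $k_{j}$ in place of $k_{0}$, for $k_{j}^{3A}\le k<k_{j+1}^{3A}$. This gives
\[
\|K_{k+1}\mu-K_{k}\mu\|_{1}\le2^{-k^{c}}\quad\text{for all large }k.
\]
So $K_{k}\mu$ converges in $L^{1}$, and $\mu$ has a density $\rho$.

It remains to improve the integrability, which we do by a stopping time argument of reverse H\"older type. For a finite measure $\zeta$ put $u_{\zeta}(g):=\int\|g^{-1}z\|^{-4}\,d\zeta(z)$. This is the Poisson integral of $\zeta$ in hyperbolic space. By \eqref{eq:geom}, there is $R$ such that $B(x^{+}(g),R\|g\|^{-2})$ has $g\mu$-mass at least $1/2$ for all $g$. On this ball, the Hardy--Littlewood maximal function $\zeta^{*}$ is at least $cu_{\zeta}(g)$. Stopping when $u_{\zeta}(g_{n})$ first exceeds $T$, we obtain
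\[
\PP\{\sup\nolimits_{n}u_{\zeta}(g_{n})>T\}\le2\mu\{\zeta^{*}>cT\}.
\]
By the maximal inequality and the absolute continuity of $\mu$, there is $T>1$ for which the right side is at most $1/2$ for every probability measure $\zeta$.

For each $g$, the function $u_{\mu}(g\,\cdot)/u_{\mu}(g)$ equals $u_{\zeta}$ for some probability measure $\zeta$. A single letter changes $u_{\mu}$ by a bounded factor. The strong Markov property therefore gives $\PP\{\sup_{n}u_{\mu}(g_{n})>(CT)^{j}\}\le2^{-j}$ for all $j$. The variables $\|g_{n}\|^{2}d(x,x^{+}(g_{n}))$ are tight, so by Fatou's theorem $u_{\mu}(g_{n})\to\rho(x)$ in probability. Hence $\mu\{\rho>(CT)^{j}\}\le2^{-j}$, and $\rho\in L^{q}$ for some $q>1$. \qed

\subsection{Proof of Theorem \ref{thm:main}(3)}

If $h<4\chi$, then $\alpha<2$ and $\mu$ is singular. Suppose that $h=4\chi$ and that $\mu$ is not singular. We show that $\mathrm{S}_{\theta}$ is uniformly discrete, adapting the nonamenability argument of Carri\`ere and Ghys \cite{CG}.

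The absolutely continuous part of $\mu$ is stationary, so by uniqueness $\mu$ has a density $\rho$. Hence $h_{F}=4\chi=h$. The measure $\theta$ is purely atomic. Let $S$ be the semigroup generated by its atoms, and let $m_{n}^{z}$ be the law of $g_{n}$ given $x=z$. Since $g_{k},g_{n},x$ form a Markov chain,
\[
I(g_{k};g_{n}\mid x)=H(g_{n})-H(g_{n-k})-kh_{F}\longrightarrow k(h-h_{F})=0\quad(n\to\infty).
\]
By Pinsker's inequality, the averages $M_{n}^{z}:=\frac{1}{n}\sum_{j\le n}m_{j}^{z}$ satisfy $\|M_{n}^{gz}-gM_{n}^{z}\|_{1}\to0$ in $\mu$-measure, for every $g\in S$. The same then holds for $\gamma\in S^{-1}S$, on the set where $\rho(z)\rho(\gamma z)>0$. So $\lambda_{n}:=\int M_{n}^{z}\,d\mu(z)$ satisfies
\[
\limsup_{n}\|\gamma\lambda_{n}-\lambda_{n}\|_{1}\lesssim\|\gamma\mu-\mu\|_{1}\quad\text{for }\gamma\in S^{-1}S.
\]
The right side tends to $0$ as $\gamma\to1$.

By the uniform Tits alternative \cite{Br2}, if a finite subset of $\G$ generates a group that is not virtually solvable, then two words of bounded length in it generate a free group of rank two. A probability measure on a countable group cannot be nearly invariant under such a pair. So for every small neighborhood $U'$ of the identity, each finite subset of $S^{-1}S\cap U'$ generates a virtually solvable group. These groups satisfy a common law. Therefore the Zariski closure of the group generated by $S^{-1}S\cap U'$ is a proper subgroup of $\G$.

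As $U'$ shrinks, these closures stabilize at a subgroup $\mathrm{H}$. For $s\in S$ we have $s^{-1}(S^{-1}S)s\subset S^{-1}S$, so $s$ normalizes $\mathrm{H}$. By Zariski density $\mathrm{H}$ is normal in $\G$, and hence $\mathrm{H}\subset\{\pm1\}$. Thus the identity is isolated in $S^{-1}S$. In particular $\theta$ has finitely many atoms, and $\mathrm{S}_{\theta}=S$ is uniformly discrete. \qed

\end{document}
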